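# Graphs with no odd hole are $\omega^{O(\omega)}$-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scott and Seymour proved that every graph with no odd hole and clique number $\omega$ has chromatic number at most $2^{2^{\omega+2}}$. We reduce this doubly exponential bound to $\omega^{5\omega}$. More precisely, we show that the vertices of such a graph can be coloured with $2\omega^5$ colours so that no maximal clique with at least two vertices is monochromatic. This is a polynomial version of the divisibility conjecture of Hoàng and McDiarmid. We also obtain the bound $(\omega^5+21c)^\omega$ in Gyárfás' complementation conjecture. The main new step is a reduction to on-line chain partitioning of partial orders.

## 1. Introduction

All graphs are finite and simple. A *hole* is an induced cycle of length at least four, and an *antihole* is the complement of a hole. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$.

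The strong perfect graph theorem [4] says that $\chi(G)=\omega(G)$ if $G$ has no odd hole and no odd antihole. Gyárfás [7] conjectured that excluding odd holes alone is enough to bound $\chi$ by a function of $\omega$.

### Previous results

Scott and Seymour [10] proved this conjecture, with the bound
$$\chi(G)\le 2^{2^{\omega(G)+2}}.$$
They remarked that it is probably nowhere near best possible. The known lower bounds are only polynomial in $\omega$, and the optimal bound for $\omega=3$ is four [5].

Hoàng and McDiarmid [8] conjectured that every odd-hole-free graph with an edge is *2-divisible*: its vertex set can be split into two sets, neither containing a maximum clique. This would give $\chi\le 2^{\omega-1}$.

To our knowledge, the general upper bound has remained doubly exponential. Its improvement to a single exponential is listed as open in the 2026 paper [9]. Even for the much smaller class of graphs in which every hole has length four, the best bound we know of is $10^{20}\,2^{\omega^2}$, due to Scott and Seymour [12]; see also [14].

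The doubly exponential bound also carries over to Scott and Seymour's proof [11] of Gyárfás' complementation conjecture, which uses [10] as its base case.

### New results

**Theorem 1.** *Every graph $G$ with no odd hole and clique number $\omega\ge1$ satisfies*
$$\chi(G)\le 2^{\omega-1}(\omega!)^5\le \omega^{5\omega}.$$

This follows from a divisibility theorem.

**Theorem 2.** *Let $G$ have no odd hole and clique number $\omega\ge 2$. Then $V(G)$ can be partitioned into at most $2\omega^5$ sets, none of which contains a maximal clique of $G$ with at least two vertices.*

The proofs give a polynomial-time algorithm for finding these colourings. The number $2\omega^5$ in Theorem 2 cannot be replaced by a constant, even for perfect graphs [3]. This does not contradict the Hoàng–McDiarmid conjecture, which concerns only *maximum* cliques.

We derive two further bounds.

**Theorem 3.** *Let $c\ge0$ be an integer, and let $G$ have clique number $\omega\ge1$. Suppose that $G$ does not contain $c+1$ odd holes that are pairwise disjoint and have no edges between them. Then*
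$$\chi(G)\le(\omega^5+21c)^\omega .$$
*In particular, this holds if $\chi(H)\le\omega(H)+c$ for every induced subgraph $H$ of the complement of $G$.*

**Theorem 4.** *If every hole of $G$ has length four and $G$ has clique number $\omega\ge1$, then $\chi(G)\le \omega!\,(\omega+1)!/2$.*

The bound in Theorem 1 is $2^{O(\omega\log\omega)}$. We do not obtain a bound of the form $C^\omega$, and we do not settle the Hoàng–McDiarmid conjecture.

### The method

As in [10], we classify the vertices into levels $L_0,L_1,\dots$ by their distance from a root. Scott and Seymour colour the relevant part of $L_{k-1}$ by induction, and then use induction again on the neighbours in $L_k$ of each colour class. This squares the bound each time $\omega$ increases by one.

We avoid the first use of induction. Instead, we colour $L_k$ with polynomially many colours so that every monochromatic clique has a common neighbour in $L_{k-1}$.

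The main step is in Section 3. We repeatedly choose a vertex of the previous level, remove its neighbours from the current level, and continue separately in each remaining component. With the right rule for choosing vertices, nonadjacency is a partial order along every branch of this process. An on-line algorithm of Felsner [6] then colours the chosen vertices properly along all branches at once. Sections 4–6 reduce the general case to this one.

The rule for choosing vertices is that of maximum cardinality search [15]. Deleting a neighbourhood and passing to a component comes from Gyárfás' path argument [7]. Recording path parities in a cograph, and the "parent rule" in Section 5, are ideas of Scott and Seymour [10]. Lemmas 7 and 8 are variants of their cograph lemmas. The proofs of Theorems 1, 2 and 4 are self-contained apart from a standard fact about cographs.

## 2. Notation

Two disjoint vertex sets are *complete* if all possible edges between them are present, and *anticomplete* if none are. A set $A$ *covers* a set $B$ if they are disjoint and every vertex of $B$ has a neighbour in $A$. A vertex set is *connected* if it induces a connected subgraph. Colourings need not be proper unless we say so.

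The length of a path is its number of edges, and its *parity* is its length modulo two. A *path through $B$* is an induced path of length at least two whose internal vertices are in $B$ and whose ends are not in $B$. In particular, its ends are distinct and nonadjacent. If $B$ is connected, any two nonadjacent vertices outside $B$ that have neighbours in $B$ are joined by a path through $B$.

We repeatedly use the following observation.

> **Parity rule.** In a graph with no odd hole, two induced paths of length at least two with the same ends and anticomplete interiors have the same parity.

Indeed, their union is a hole.

A *cograph* is a graph with no induced four-vertex path. Every cograph with at least two vertices has a partition into two nonempty sets that are complete or anticomplete [13]. It follows by induction that $\chi=\omega$ for cographs.

## 3. Covers in which all paths are even

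Call a sequence $(x_1,\dots,x_m)$ of distinct vertices of a graph *transitive* if the following holds for all $i<j<k$: whenever $x_ix_j$ and $x_jx_k$ are nonedges, so is $x_ix_k$.

The next lemma is Felsner's theorem on up-growing partial orders [6], stated for graphs. We include the short proof, which uses the algorithm of Agarwal and Garg [1]; see also [2].

**Lemma 5.** *Let $H$ be a graph with $\omega(H)\le t$. There is a function $\varphi$ from the nonempty transitive sequences of $H$ to $\{1,\dots,\binom{t+1}2\}$ such that, for every transitive sequence $(x_1,\dots,x_m)$, the map*
$$x_i\longmapsto\varphi(x_1,\dots,x_i)$$
*is a proper colouring of $H[\{x_1,\dots,x_m\}]$.*

**Proof.** Write $x_i\prec x_j$ if $i<j$ and $x_i,x_j$ are nonadjacent. This is a partial order, and its chains are stable sets.

We read the sequence one vertex at a time and maintain a partition of the vertices read so far into chains. The chains are numbered in order of creation, and the colour of a vertex is the number of its chain. The *top* of a chain is its latest vertex. We also keep the chains distributed among families $\mathcal F_1,\dots,\mathcal F_t$, initially empty, so that:

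- $|\mathcal F_j|\le j$ for each $j$;
- the tops of the chains in each $\mathcal F_j$ form a clique.

When a vertex $x$ arrives, choose the least $j$ such that either $|\mathcal F_j|<j$ or some chain of $\mathcal F_j$ has its top nonadjacent to $x$. Such a $j$ exists, since otherwise $x$ and the tops in $\mathcal F_t$ form a clique of size $t+1$.

If some chain of $\mathcal F_j$ has its top nonadjacent to $x$, add $x$ to the lowest-numbered such chain $K$. Otherwise create a new chain $K=\{x\}$. If $j=1$, set $\mathcal F_1=\{K\}$. If $j>1$, make the simultaneous replacement
$$(\mathcal F_{j-1},\ \mathcal F_j)\ \longleftarrow\ (\mathcal F_j\setminus\{K\},\ \mathcal F_{j-1}\cup\{K\}).$$

The size conditions are preserved. So are the clique conditions, since by the choice of $j$ the vertex $x$ is adjacent to every top in the old $\mathcal F_{j-1}$. Thus there are never more than $1+\dots+t$ chains. The colour of $x_i$ depends only on $(x_1,\dots,x_i)$, as required. ∎

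**Lemma 6.** *Let $G$ have no odd hole, with $\omega(G)\le\omega$. Suppose that $A$ covers $B$, and that every path through $B$ with both ends in $A$ is even. Then $B$ can be coloured with $\binom{\omega+1}2$ colours so that every nonempty monochromatic clique has a common neighbour in $A$.*

**Proof.** Let $\varphi$ be given by Lemma 5 for $G[A]$.

A *state* is a pair $(\sigma,C)$, where $\sigma$ is a possibly empty sequence of distinct vertices of $A$, and $C\subseteq B$ is a nonempty connected set anticomplete to the vertices of $\sigma$. Let $A_C$ be the set of vertices of $A$ with a neighbour in $C$. It is nonempty and contains no vertex of $\sigma$. Let $N_\sigma(y)$ be the set of neighbours of $y$ in $\sigma$, and write $\sigma y$ for the sequence obtained by appending $y$ to $\sigma$.

A state is *good* if:

- **(I)** for all nonadjacent $y,y'\in A_C$, one of $N_\sigma(y),N_\sigma(y')$ contains the other;
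- **(II)** $\sigma y$ is transitive for every $y\in A_C$.

*The process.* Begin with the states $(\varnothing,C)$, where $C$ ranges over the vertex sets of components of $G[B]$. These states are good.

At a good state $(\sigma,C)$, choose $x\in A_C$ with $|N_\sigma(x)|$ maximum. By (I),
$$N_\sigma(y)\subseteq N_\sigma(x)\quad\text{for every }y\in A_C\text{ nonadjacent to }x. \tag{1}$$
Give every neighbour of $x$ in $C$ the colour $\varphi(\sigma x)$, and call $x$ its *owner*. Then continue separately with each state $(\sigma x,C')$, where $C'$ is the vertex set of a component of $G[C\setminus N(x)]$.

*Each new state is good.* We have $A_{C'}\subseteq A_C\setminus\{x\}$.

For (II), let $y\in A_{C'}$. Both $\sigma x$ and $\sigma y$ are transitive, so we need only check triples $(r,x,y)$ with $r$ in $\sigma$. If $rx$ and $xy$ are nonedges, then $ry$ is a nonedge by (1).

Suppose that (I) fails in the new state for nonadjacent $y,y'\in A_{C'}$. By (I) for the old state, we may assume $N_\sigma(y')\subseteq N_\sigma(y)$. These sets become incomparable when $x$ is appended. Hence $x$ is adjacent to $y'$ and not to $y$, and some $r$ in $\sigma$ is adjacent to $y$ and not to $y'$. By (1), $r$ is adjacent to $x$. Thus
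$$y-r-x-y'$$
is an induced path of length three.

There is also a path through $C'$ between $y$ and $y'$, and it is even by hypothesis. Since $\{r,x\}$ is anticomplete to $C'$, this contradicts the parity rule. So the new state is good.

Each step colours at least one new vertex. The process therefore ends with all of $B$ coloured.

*Monochromatic cliques.* Let $Q\subseteq B$ be a nonempty monochromatic clique. At every stage, the uncoloured vertices of $Q$ lie in a single component. Hence $Q$ is coloured along a single branch of the process.

Let $(\sigma,C)$ be the last state on this branch at which a vertex $v\in Q$ is coloured, and let $x$ be the owner of $v$. We claim that $x$ is adjacent to every $u\in Q$.

This is clear if $u$ is coloured at the same state. Otherwise, the owner $r$ of $u$ occurs in $\sigma$. Since $u$ and $v$ have the same colour, Lemma 5 applied to $\sigma x$ shows that $r$ and $x$ are nonadjacent. Also, $r$ and $v$ are nonadjacent because $v\in C$. If $u$ were nonadjacent to $x$, then $r-u-v-x$ would be an odd path through $B$ with ends in $A$. This proves the claim. ∎

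A vertex of $A$ may be chosen on several branches, and may receive different colours on them. The argument does not produce a proper colouring of $G[A]$, and does not need one.

## 4. Parities described by a cograph

The next lemma deals with odd paths, provided that their ends are described by a cograph.

**Lemma 7.** *Let $G$ be a graph with $\omega(G)\le\omega$. Let $D_1,\dots,D_m$ be pairwise anticomplete sets whose union covers $B$. Suppose that $J$ is a cograph on $\{1,\dots,m\}$ such that, for $i\ne j$, a path through $B$ with one end in $D_i$ and the other in $D_j$ is odd if and only if $ij\in E(J)$.*

*For $v\in B$, let $\iota(v)$ be the least $i$ such that $v$ has a neighbour in $D_i$. Then $B$ has a colouring with $\omega$ colours with the following property: if $u,v\in B$ are adjacent and have the same colour, and $\iota(u)<\iota(v)$, then every neighbour of $v$ in $D_{\iota(v)}$ is adjacent to $u$.*

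**Proof.** For each $v\in B$, fix a neighbour $p(v)\in D_{\iota(v)}$. Let $O$ be the graph on $B$ consisting of the edges $uv$ of $G[B]$ with $\iota(u)\iota(v)\in E(J)$. For all $u,v\in B$,
$$\iota(u)\iota(v)\in E(J)\quad\Longrightarrow\quad p(u)v\notin E(G), \tag{2}$$
since otherwise $p(u)-v-p(v)$ is a path through $B$ of the wrong parity.

We prove by induction on $|X|$ that $\chi(O[X])=\omega(O[X])$ for every $X\subseteq B$. We may assume that $O[X]$ is connected and $|X|\ge2$. Then $J[\iota(X)]$ is a connected cograph with at least two vertices. So $\iota(X)$ has a partition into nonempty sets $I_1,I_2$ that are complete in $J$. Put $X_h=\{v\in X:\iota(v)\in I_h\}$ for $h=1,2$. The graphs $O$ and $G$ have the same edges between $X_1$ and $X_2$.

Let $uv$ be an edge of $O[X_1]$, and suppose that $w\in X_2$ is adjacent to $v$ and not to $u$. The indices $\iota(u),\iota(v),\iota(w)$ are pairwise adjacent in $J$. By (2), and because the sets $D_i$ are pairwise anticomplete,
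$$p(w)-w-v-u-p(u)$$
is an induced path of $G$. It is even, although $\iota(w)\iota(u)\in E(J)$. This is a contradiction.

The same argument applies with $X_1$ and $X_2$ exchanged. Hence each component of $O[X_1]$ is complete or anticomplete in $O$ to each component of $O[X_2]$.

Let $t=\omega(O[X])$. By induction, properly colour each component $P$ of $O[X_1]$ with the first $\omega(P)$ colours of $\{1,\dots,t\}$. Properly colour each component $R$ of $O[X_2]$ with the last $\omega(R)$ colours. If $P$ and $R$ are complete to each other, then $\omega(P)+\omega(R)\le t$, so they use disjoint sets of colours. This completes the induction.

In particular, $O$ has a proper colouring with $\omega$ colours. We check that it has the required property. Let $u,v$ be adjacent in $G$ and have the same colour, with $\iota(u)<\iota(v)$. Then $\iota(u)\iota(v)\notin E(J)$. By the definition of $\iota(v)$, the vertex $p(u)$ is nonadjacent to $v$. If $a\in D_{\iota(v)}$ were adjacent to $v$ and not to $u$, then $p(u)-u-v-a$ would be an odd path through $B$, a contradiction. ∎

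## 5. Finding the cographs

**Lemma 8.** *Let $Y$ be a connected graph with $\omega(Y)\le\omega$, where $\omega\ge2$. Let $S\subseteq V(Y)$ be nonempty. Suppose that, for any two distinct vertices of $S$, all induced paths of $Y$ between them have the same parity. Let $J$ be the graph on $S$ in which two vertices are adjacent when this parity is odd.*

*Then $S$ can be partitioned into at most $2(\omega-1)$ sets, each of which is stable in $Y$ and induces a cograph in $J$.*

**Proof.** Fix $s_0\in S$, and split $S$ into two sets according to the parity of the distance from $s_0$ in $Y$. Let $T$ be one of these sets, assumed nonempty. It suffices to prove that $\chi(Y[T])\le\omega-1$ and that $J[T]$ is a cograph.

Choose an integer $d$ that is larger than, and has the same parity as, the distances from $s_0$ to the vertices of $T$. To each $t\in T$, attach a new pendant path of length $d-\operatorname{dist}(s_0,t)$, and call its other end $t'$. Let $Y'$ be the resulting graph, and let $T'=\{t':t\in T\}$.

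We have $\omega(Y')\le\omega$. For any two distinct vertices of $T'\cup\{s_0\}$, all induced paths between them have the same parity. The pendant paths are even, so the parity for $t'_1,t'_2$ equals the parity for $t_1,t_2$. Below, adjacency refers to $Y'$ unless another graph is named.

Put $M_d=T'$. For $i=d-1,\dots,0$, choose an inclusion-minimal set $M_i$ of vertices at distance $i$ from $s_0$ that covers $M_{i+1}$. Thus $M_0=\{s_0\}$. The *parents* of a vertex of $M_i$ are its neighbours in $M_{i-1}$. Write $M_{\le i}=M_0\cup\dots\cup M_i$; this set is connected. Every path from $t'$ to $s_0$ contains $t$, so $T\subseteq M_{\le d}$.

By minimality, each vertex of $M_i$ with $i<d$ is the only parent of some vertex of $M_{i+1}$. Hence each $v\in M_i$ has a *tail*: a path $v=v_i,v_{i+1},\dots,v_d$ in which $v_j\in M_j$, and $v_j$ is the only parent of $v_{j+1}$ for $i\le j<d$.

**Claim 1 (parent rule).** *Adjacent vertices $u,v\in M_i$ have the same parents.*

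Suppose that $p$ is a parent of $u$ but not of $v$. Take a shortest path from $s_0$ to $p$, continue to $u$ and then to $v$, and follow a tail of $v$. This is an induced path of length $d+1$ from $s_0$ to a vertex of $T'$. A shortest path with the same ends has length $d$, a contradiction.

**Claim 2.** *For distinct $u,v\in M_i$, all induced paths between them in $Y'[M_{\le i}]$ have the same parity.*

Take tails $(u_j)$ and $(v_j)$. If $j<d$ and $u_j\ne v_j$, then $u_{j+1}$ and $v_{j+1}$ have different parent sets. They are therefore distinct, and nonadjacent by Claim 1. It follows that the tails are disjoint and have no edge between them, except possibly $uv$.

So adding the tails to any induced $u$–$v$ path in $Y'[M_{\le i}]$ gives an induced path between $u_d$ and $v_d$, with $2(d-i)$ more edges. This proves Claim 2.

Let $J_i$ be the graph on $M_i$ in which two vertices are adjacent when the parity in Claim 2 is odd. Then $J_d$ is isomorphic to $J[T]$.

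**Claim 3.** *Let $i\ge1$, and let $D$ be the vertex set of a component of $Y'[M_i]$. Then $J_i[D]=Y'[D]$, and this is a cograph with clique number at most $\omega-1$. Every vertex of $M_i\setminus D$ is complete or anticomplete to $D$ in $J_i$.*

By Claim 1, all vertices of $D$ have the same nonempty set of parents. This gives the bound on the clique number. It also shows that any two nonadjacent vertices of $D$ are joined by an induced path of length two in $Y'[M_{\le i}]$. By Claim 2, $J_i[D]=Y'[D]$, and this graph has no induced path of length three.

For $w\in M_i\setminus D$ and $u\in D$, take a path through $M_{\le i-1}$ between $w$ and $u$. Replacing $u$ by any other vertex of $D$ gives an induced path of the same length. This proves Claim 3.

By Claim 3, each $Y'[M_i]$ is properly $(\omega-1)$-colourable. The sets $M_i$ that meet $T$ have indices of the same parity, so they are pairwise anticomplete. Therefore $\chi(Y[T])\le\omega-1$. One more claim completes the proof.

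**Claim 4.** *Every $J_i$ is a cograph.*

Suppose not, and choose $i$ minimum such that $J_i$ has an induced path $u_1-u_2-u_3-u_4$. Then $i\ge1$.

For any set of two or three vertices of a four-vertex path, some other vertex of the path has both a neighbour and a nonneighbour in that set. Claim 3 therefore implies that $u_1,\dots,u_4$ lie in four different components of $Y'[M_i]$. In particular, they are pairwise nonadjacent in $Y'$.

Let $P_j\neq\varnothing$ be the set of parents of $u_j$. For $j\ne k$ we have:

- **(a)** If $u_ju_k\in E(J_i)$, then $P_j\cap P_k=\varnothing$.
- **(b)** If $p\in P_j\setminus P_k$ and $q\in P_k\setminus P_j$, then $pq\in E(J_{i-1})$ if and only if $u_ju_k\in E(J_i)$.

For (a), a common parent would give an induced path of length two. For (b), note that $i\ge 2$ since $p\ne q$. Take an induced $p$–$q$ path with all internal vertices, if any, in $M_{\le i-2}$. Adding $u_j$ and $u_k$ gives an induced path with two more edges.

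By (a) and (b), the pairs $(P_1,P_2)$, $(P_2,P_3)$ and $(P_3,P_4)$ are disjoint and complete in $J_{i-1}$.

Suppose that some $p$ lies in $P_1\cap P_4$. Then $p\in P_4\setminus P_2$, and $p$ is complete to $P_2$ in $J_{i-1}$. By (b) for $u_2,u_4$, we get $P_2\subseteq P_4$. Symmetrically, $P_3\subseteq P_1$. Thus
$$P_2\subseteq P_4\setminus P_1\qquad\text{and}\qquad P_3\subseteq P_1\setminus P_4.$$
Since $P_2$ is complete to $P_3$ in $J_{i-1}$, this contradicts (b) for $u_1,u_4$.

Hence $P_1\cap P_4=\varnothing$, and by (b) these two sets are anticomplete in $J_{i-1}$. Since $P_3$ is complete to $P_4$ in $J_{i-1}$, it follows that $P_1\cap P_3=\varnothing$. Symmetrically, $P_2\cap P_4=\varnothing$.

So the four parent sets are pairwise disjoint. By (b), choosing one vertex from each gives an induced four-vertex path in $J_{i-1}$. This contradicts the choice of $i$. ∎

## 6. Colouring a level

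**Theorem 9.** *Let $G$ be a connected graph with no odd hole and with $\omega(G)\le\omega$, where $\omega\ge2$. Fix a vertex $z$, and let $L_k$ be the set of vertices at distance $k$ from $z$. For every $k\ge1$, the set $L_k$ can be coloured with at most $\omega^5$ colours so that every nonempty monochromatic clique has a common neighbour in $L_{k-1}$.*

**Proof.** For $k=1$, one colour suffices. For $k=2$, every path through $L_2$ with ends in $L_1$ is even, by the parity rule and the two-edge path via $z$. So Lemma 6 applies.

Assume that $k\ge3$. We may treat the components of $G[L_k]$ separately, so let $B$ be the vertex set of one of them. Define the following sets:

- $A$ is the set of vertices of $L_{k-1}$ with a neighbour in $B$;
- $S$ is an inclusion-minimal subset of $L_{k-2}$ that covers $A$;
- $U=L_0\cup\dots\cup L_{k-3}$.

Then $U$ is connected, covers $S$, and is anticomplete to $A\cup B$. Also, $S$ is anticomplete to $B$. Let $Y=G[U\cup S]$, which is connected.

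**Step 1: partitioning $S$.**

Let $s,s'\in S$ be distinct and nonadjacent. By minimality of $S$, there are $a,a'\in A$ whose only neighbours in $S$ are $s$ and $s'$, respectively. Since $B$ is connected, there is a path $R$ through $\{a,a'\}\cup B$ between $s$ and $s'$. Its interior is anticomplete to $V(Y)\setminus\{s,s'\}$. By the parity rule, every induced $s$–$s'$ path in $Y$ has the parity of $R$.

For adjacent $s,s'$, the only induced path between them is their edge. Thus $Y$ and $S$ satisfy the hypotheses of Lemma 8.

Let $\pi(s,s')\in\{0,1\}$ be the parity of the induced $s$–$s'$ paths in $Y$, and set $\pi(s,s)=0$. Let $J$ be the graph on $S$ whose edges are the pairs with $\pi=1$. Comparing with a path through $U$, the parity rule gives:
$$\text{every path through }A\cup B\text{ with ends }s,s'\in S\text{ has parity }\pi(s,s'). \tag{3}$$

By Lemma 8, partition $S$ into at most $2(\omega-1)$ stable sets, each inducing a cograph in $J$.

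**Step 2: partitioning $A$ and $B$.**

Assign each vertex of $A$ to one part of $S$ in which it has a neighbour. For each part $S'$, apply Lemma 7 to the vertices assigned to it. Take the sets $D_i$ to be the singletons of $S'$, and the cograph to be $J[S']$. The hypothesis of the lemma holds by (3).

In the resulting colouring, any two adjacent vertices of the same colour have a common neighbour in $S'$. If their indices $\iota$ differ, this is the conclusion of Lemma 7. If their indices agree, it is immediate.

We have thus partitioned $A$ into at most $2(\omega-1)\omega$ classes. Each class $A'$ has an associated stable set $S'\subseteq S$ such that:

- $J[S']$ is a cograph;
- $S'$ covers $A'$;
- any two adjacent vertices of $A'$ have a common neighbour in $S'$.

Assign each vertex of $B$ to one class of $A$ in which it has a neighbour. For the rest of the proof, fix a class $A'$ with its associated set $S'$, and let $B'$ be the set of vertices assigned to $A'$.

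**Step 3: the parities between vertices of $A'$.**

Since $S'$ is stable, (3) implies:
$$\text{if }s,s'\in S'\text{ have a common neighbour in }A,\text{ then }\pi(s,s')=0. \tag{4}$$

Let $a,b\in A'$ be distinct and nonadjacent. Let $R$ be any path through $B$ between them; at least one exists. Let $s,s'\in S'$ be any neighbours of $a,b$, respectively. We claim that $R$ has parity $\pi(s,s')$.

If $sb$ and $s'a$ are both nonedges, then adding $s$ and $s'$ to $R$ gives a path through $A\cup B$, and the claim follows from (3). Otherwise we may assume by symmetry that $s$ is adjacent to $b$. The parity rule, applied to $R$ and $a-s-b$, shows that $R$ is even. Also $\pi(s,s')=0$ by (4). This proves the claim.

Consequently, all paths through $B$ between $a$ and $b$ have the same parity $\rho(a,b)$, and
$$\rho(a,b)=\pi(s,s')\quad\text{for all }s\in N(a)\cap S'\text{ and }s'\in N(b)\cap S'. \tag{5}$$

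Now let $a,a'\in A'$ be adjacent, and let $b\in A'$ be distinct from and nonadjacent to both. Since $a$ and $a'$ have a common neighbour in $S'$, (5) gives
$$\rho(a,b)=\rho(a',b). \tag{6}$$

Let $D_1,\dots,D_m$ be the vertex sets of the components of $G[A']$.

*Within each $D_i$, all the parities $\rho$ are even.* Let $a_0-a_1-\dots-a_n$ be an induced path in $G[D_i]$, with $n\ge2$. Choose a common neighbour $s\in S'$ of $a_0,a_1$, and a common neighbour $s'\in S'$ of $a_1,a_2$. By (4) and (5),
$$\rho(a_0,a_2)=\pi(s,s')=0.$$
Repeated use of (6) gives $\rho(a_0,a_n)=0$. Hence every path through $B$ with both ends in $D_i$ is even.

*Between the sets $D_i$, the parities are described by a cograph.* For each $i$, choose $s_i\in S'$ with a neighbour in $D_i$. For $i\ne j$, the function $\rho$ is constant on $D_i\times D_j$ by (6), and its value is $\pi(s_i,s_j)$ by (5).

Let $J'$ be the graph on $\{1,\dots,m\}$ in which $ij$ is an edge when $\pi(s_i,s_j)=1$. If $i\neq j$ and $s_i=s_j$, then $i$ and $j$ have the same neighbours in $J'$, so they do not lie together in an induced four-vertex path. An induced four-vertex path in $J'$ would therefore give one in $J[S']$. Thus $J'$ is a cograph.

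**Step 4: colouring $B'$.**

Apply Lemma 7 to $D_1,\dots,D_m$, the set $B'$ and the cograph $J'$. This gives a first colouring of $B'$, with $\omega$ colours. Let $\iota$ be as in that lemma, and put $B_i=\{v\in B':\iota(v)=i\}$.

By Step 3, Lemma 6 applies to each pair $D_i,B_i$. Using the same $\binom{\omega+1}2$ colours for every $i$, we obtain a second colouring of $B'$. Give each vertex of $B'$ the ordered pair of its two colours.

Let $Q\subseteq B'$ be a nonempty monochromatic clique. Choose $j$ maximum such that $Q\cap B_j\ne\varnothing$. By Lemma 6, some $a\in D_j$ is complete to $Q\cap B_j$. Fix $v\in Q\cap B_j$. Every $u\in Q\setminus B_j$ is adjacent to $v$, has the same first colour as $v$, and satisfies $\iota(u)<\iota(v)$. By Lemma 7, $u$ is adjacent to $a$. Thus $a\in L_{k-1}$ is a common neighbour of $Q$.

Finally, use disjoint sets of colours for the different classes $A'$. The number of colours used on $B$ is at most
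$$2(\omega-1)\omega\cdot\omega\cdot\binom{\omega+1}2=\omega^3(\omega^2-1)<\omega^5. \qquad ∎$$

**Proof of Theorem 2.** We may assume that $G$ is connected. Choose a root and colour each level $L_k$ with $k\ge1$ by Theorem 9. Use one set of $\omega^5$ colours for the even levels and a disjoint set for the odd levels. Give the root any colour from the even set.

A monochromatic clique with at least two vertices lies in a single level $L_k$ with $k\ge1$. It has a common neighbour in $L_{k-1}$, so it is not maximal. ∎

**Proof of Theorem 1.** We use induction on $\omega$; the case $\omega=1$ is trivial. For $\omega\ge2$, each part given by Theorem 2 induces an odd-hole-free graph with clique number at most $\omega-1$. Hence
$$\chi(G)\le 2\omega^5\cdot 2^{\omega-2}\bigl((\omega-1)!\bigr)^5=2^{\omega-1}(\omega!)^5.$$
The second inequality of the theorem also follows by induction. Indeed, $(\omega/(\omega-1))^{\omega-1}\ge2$, so $2\omega^5(\omega-1)^{5(\omega-1)}\le\omega^{5\omega}$. ∎

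**The algorithm.** Each construction above runs in time polynomial in $|V(G)|$, with an exponent independent of $\omega$. The operations needed are computing distances, components, inclusion-minimal covers and cograph decompositions, together with the procedures of Lemmas 5–7. The process in Lemma 6 has at most $|B|$ steps, and the recursion in Lemma 7 splits its input into disjoint sets. No step needs to know $\omega$, which is used only to bound the number of colours.

The recursion proving Theorem 1 has depth at most $\omega-1$, and its subproblems at each depth are vertex-disjoint. So the colourings in Theorems 1 and 2 can be found in polynomial time.

## 7. Complementation, and graphs whose holes have length four

We need the following result of Scott and Seymour.

**Theorem 10** ([11, Theorem 1.4]). *Let $G$ be a graph in which the neighbourhood of every vertex has chromatic number at most $\tau$, and let $C$ be a shortest odd hole of $G$. Then the set of vertices outside $C$ with a neighbour in $C$ has chromatic number at most $21\tau$.*

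**Proof of Theorem 3.** We follow the induction in [11], with Theorem 1 as the new base case. Put $F(\kappa,c)=(\kappa^5+21c)^\kappa$ for $\kappa\ge1$ and $c\ge0$. We show by induction on $\kappa+c$ that $\chi(G)\le F(\kappa,c)$ whenever $\omega(G)\le\kappa$ and $G$ has no $c+1$ pairwise anticomplete odd holes.

This is trivial if $\kappa=1$, and follows from Theorem 1 if $G$ has no odd hole. We may therefore assume that $\kappa\ge2$ and $c\ge1$, and choose a shortest odd hole $C$. Let $N$ be the set of vertices outside $C$ with a neighbour in $C$, and let $X=V(G)\setminus(V(C)\cup N)$.

Every neighbourhood has clique number at most $\kappa-1$. By induction and Theorem 10, $\chi(G[N])\le21F(\kappa-1,c)$.

The graph $G[X]$ has no $c$ pairwise anticomplete odd holes, so $\chi(G[X])\le F(\kappa,c-1)$. Since $X$ is anticomplete to $V(C)$ and $F(\kappa,c-1)\ge3$, the same colours suffice for $X\cup V(C)$. Therefore
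$$
\begin{aligned}
\chi(G)&\le F(\kappa,c-1)+21F(\kappa-1,c)\\
&\le\bigl(\kappa^5+21(c-1)+21\bigr)(\kappa^5+21c)^{\kappa-1}=F(\kappa,c).
\end{aligned}
$$

For the last assertion of the theorem, suppose that $G$ has $c+1$ pairwise anticomplete odd holes. In the complement of $G$, their vertices induce a graph $H$ consisting of $c+1$ pairwise complete odd antiholes. This graph satisfies $\chi(H)=\omega(H)+c+1$, contrary to the hypothesis. ∎

**Proof of Theorem 4.** We may assume that $G$ is connected and $\omega\ge2$. Take the distance levels from any root.

For $k\ge2$, a path through $L_k$ with ends in $L_{k-1}$ forms a hole together with a path through $L_0\cup\dots\cup L_{k-2}$. It therefore has length two. For $k=1$ there are no such paths. Thus Lemma 6 applies directly with $A=L_{k-1}$ and $B=L_k$, for every $k\ge1$.

Using separate colours for the even and odd levels, we partition $V(G)$ into at most $\omega(\omega+1)$ sets, each with clique number less than $\omega$. By induction,
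$$\chi(G)\le\prod_{j=2}^{\omega}j(j+1)=\frac{\omega!\,(\omega+1)!}{2}. \qquad ∎$$
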